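\documentclass[10pt]{article}
\usepackage[leqno]{amsmath}
\usepackage{amssymb,amsthm,fullpage,hyperref}

\newtheorem{thm}{Theorem}
\newtheorem{la}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{df}[thm]{Definition}
\newtheorem{op}[thm]{Open Problem}

\DeclareMathOperator*{\Ex}{\mathbb{E}}
\renewcommand{\Pr}{\mathop{\mathbb{P}}}
\newcommand{\uhr}{{\upharpoonright}}
\newcommand{\R}{\mathbf{R}}
\newcommand{\eps}{\varepsilon}
\newcommand{\Stars}{\mathrm{Stars}}
\newcommand{\Vars}{\mathrm{Vars}}
\newcommand{\poly}{\mathrm{poly}}

\begin{document}

\title{Derandomizing Karp--Luby in Almost Polynomial Time}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We give a deterministic algorithm that counts the satisfying assignments of a DNF formula, with $n$ variables and $m$ terms of arbitrary width, up to a \emph{multiplicative} factor $1+\eps$ in time
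\[
  \poly(n)\cdot 2^{O(\lambda\,\log\lambda\,\log(\lambda/\eps))}
  \quad\text{ where }\quad \lambda=\log(m/\eps).
\]
For instance, the time is $\poly(n)\cdot m^{O((\log\log m)^2)}$ when $\eps\ge 1/(\log m)^{O(1)}$. The previous bound was $\poly(n)\cdot m^{\widetilde O(\log m)}$, even for constant $\eps$. The algorithm is a greedy least-squares procedure. Its analysis rests on a relative-error form of Rossman's shrinkage bound for DNF formulas.
\end{abstract}

\section{Introduction}

DNF counting is a basic test case for derandomization. Given a formula $F=T_1\vee\dots\vee T_m$, where each \emph{term} $T_j$ is a conjunction of literals, the task is to estimate the fraction $\Pr[F]$ of inputs in $\{0,1\}^n$ that satisfy $F$. Exact computation is $\#\mathrm P$-hard \cite{Val}. Karp and Luby \cite{KL,KLM} gave a randomized algorithm that finds $\Pr[F]$ within a factor $1+\eps$ in time $\poly(n,m,1/\eps)$. The search for a deterministic counterpart goes back to Luby and Veli\v{c}kovi\'c \cite{LV}. For the weaker goal of \emph{additive} error, a line of work \cite{AW,LV,LVW,Tre} led to an almost polynomial running time.

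\begin{thm}[Additive approximation \cite{GMR}]\label{thm:GMR}
For $m=\poly(n)$ and $\eps=1/(\log n)^{O(1)}$, the value $\Pr[F]$ can be computed deterministically up to additive error $\eps$ in time $n^{\widetilde O(\log\log n)}$.
\end{thm}

When $\Pr[F]\ge1/\poly(n)$, such a result can be made multiplicative by taking the OR of disjoint copies of $F$. In general $\Pr[F]$ is exponentially small, and one turns to the reduction of Karp and Luby. Regard terms as sets of literals, and let
\[
  G_j:=\bigwedge_{i<j\,:\,T_i\text{ is consistent with }T_j}\neg(T_i\setminus T_j).
\]
Given that $T_j$ is true, the CNF formula $G_j$ says that it is the first true term. Therefore
\begin{equation}\label{eq:KL}
  \Pr[F]=\sum_{j\in[m]}2^{-|T_j|}\,\Pr[G_j]
  \qquad\text{and}\qquad
  \sum_{j\in[m]}2^{-|T_j|}\le m\cdot\Pr[F].
\end{equation}
It thus suffices to estimate each $\Pr[G_j]$ with additive error $\eps/m$. At this accuracy, however, known methods \cite{DETT,GMR,Tal} take time $2^{\widetilde O(\log^2(m/\eps))}$. To our knowledge, this has remained the best deterministic bound for multiplicative approximation, even when $\eps$ is constant. Our main result brings the multiplicative problem down to almost polynomial time.

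\begin{thm}[Multiplicative approximation]\label{thm:main}
There is a deterministic algorithm which, given a DNF formula $F$ with $n$ variables and $m\ge2$ terms and given $0<\eps\le1/2$, outputs a number $Z$ with
\[
  \Pr[F]\le Z\le(1+\eps)\Pr[F]
\]
in time $\poly(n)\cdot2^{O(\lambda\log\lambda\log(\lambda/\eps))}$, where $\lambda=\log(m/\eps)$.
\end{thm}

Apart from the factor $\poly(n)$, the running time is
\[
\begin{cases}
m^{O((\log\log m)^2)} &\text{for }\eps=1/(\log m)^{O(1)},\\[2pt]
m^{O(\sqrt{\log m}\,\log\log m)} &\text{for }\eps=2^{-\sqrt{\log m}},\\[2pt]
m^{O(\log m\,\log\log m)} &\text{for }\eps=1/m^{O(1)}.
\end{cases}
\]
The last case only matches what was known. We also stress that Theorem \ref{thm:main} falls short of a full derandomization: whether polynomial time is possible for constant $\eps$ remains open (Open Problem \ref{op:poly}).

\subsection{Shrinkage and absolute vs.\ relative error}

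The probabilities $\Pr[G_j]$ that matter in (\ref{eq:KL}) really can be polynomially small. We show that the formulas $G_j$ are nevertheless easier than general CNF formulas, because of the way they respond to random restrictions. Our starting point is the following theorem, in which $\mathsf{DL}$ is decision list size and $\R_p$ is the $p$-random restriction.

\begin{thm}[Shrinkage of decision lists \cite{Ros}]\label{thm:Ros}
For every function $f$ on $\{0,1\}^n$,
\[
  \Ex[\ \mathsf{DL}(f\uhr\R_p)\ ]\le\mathsf{DL}(f)^{\gamma(p)}
  \quad\text{ where }\quad \gamma(p)=\log_{2/(1-p)}\tfrac{1+p}{1-p}.
\]
\end{thm}

We use both halves of its proof. One is an encoding argument that counts the \emph{useful indices} of a list, a notion due to Lovett, Wu and Zhang \cite{LWZ}. The other is an application of Jensen's inequality, to the distribution of the first term satisfied by a restriction, which replaces width by the logarithm of size.

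Write $\R^\tau$ for $\R_p$ with $p=1-e^{-\tau}$. For a CNF formula $G$, let
\[
  \sigma_G(\tau):=\Pr[\ \R^\tau\text{ falsifies no clause of }G\ ].
\]
This function increases from $\sigma_G(0)=\Pr[G]$. The Jensen argument shows that it increases slowly for the formulas in (\ref{eq:KL}), on the scale of $\Pr[F]$ itself.

\begin{thm}[Relative shrinkage]\label{thm:shrink}
For every DNF formula $F$ with $m$ terms and every $\tau\ge0$,
\[
  \sum_{j\in[m]}2^{-|T_j|}\,\sigma_{G_j}(\tau)\le m^{\tau/(\tau+\ln2)}\cdot\Pr[F].
\]
\end{thm}

The encoding argument turns slow growth into polynomial approximation. For a width parameter $w$, define
\[
  \Phi(G):=2^{-w}+\sum_{\ell=0}^\infty e^{-2\ell}\,\sigma_G(\ell/w).
\]

\begin{thm}[One-sided approximation with relative error]\label{thm:approx}
Let $w\ge2$ and $0<\eps\le1/2$. Let $G=\neg S_1\wedge\dots\wedge\neg S_M$, where each term $S_i$ has between $1$ and $w$ literals. There are real polynomials $q_1,\dots,q_M$, of degree at most $k=O(w\log(w/\eps))$ and Fourier $\ell_1$-norm $w^{O(k)}$, such that
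\[
  \Ex\Big[\ \Big(1-\sum_{i\in[M]}S_iq_i\Big)^2\ \Big]\le\Pr[G]+\eps\cdot\Phi(G).
\]
\end{thm}

Whatever the polynomials $q_i$ are, the left side is at least $\Pr[G]$. Our algorithm minimizes it greedily for each $G_j$, and Theorem \ref{thm:shrink} shows that the errors add up to $O(\eps\Pr[F])$.

\subsection{Other related work}

Squares of the form $(1-\sum_iS_iq_i)^2$ come from Razborov's proof \cite{Raz} of Bazzi's theorem \cite{Baz}, and De, Etesami, Trevisan and Tulsiani \cite{DETT} bounded their $\ell_1$-norm. Those proofs have absolute error, and they add up the errors of the individual terms. This leads to degree $\log^2m$. Trevisan \cite{Tre} gave an efficient deterministic multiplicative approximation for formulas of constant width. Servedio and Tan \cite{ST} used additive approximation to find satisfying assignments of dense CNF formulas.

We also borrow three standard devices: damping high Fourier levels by random restrictions \cite{LMN}, building a smooth cutoff as a convolution of intervals \cite[\S1.3]{Hor}, and orthogonal matching pursuit \cite{PRK}.

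\section{Preliminaries}

Logarithms are base $2$ unless written $\ln$. Inputs $x\in\{0,1\}^n$ are uniformly distributed.

\subsection{Terms and restrictions}

A \emph{term} $S$ is a set of literals on distinct variables, identified with the $0/1$-valued conjunction of those literals. Its variable set is $\Vars(S)$. We write a CNF formula as a conjunction of negated terms, which we call its \emph{forbidden terms}. A \emph{decision list} of width $w$ is a sequence of terms with at most $w$ literals each, labeled by arbitrary outputs and followed by a default output. It returns the label of the first true term.

A set is \emph{$p$-random} if it contains each variable independently with probability $p$. The restriction $\R_p$ leaves a $p$-random set free and gives the other variables uniform values. The free set of a restriction $\rho$ is $\Stars(\rho)$. We say that $\rho$ \emph{satisfies} $S$ if $S\uhr\rho\equiv1$. So $\sigma_G(\tau)$ is the probability that $\R^\tau$ satisfies no forbidden term of $G$. Freeing an independent $(1-e^{-t})$-random set of variables turns $\R^\tau$ into $\R^{\tau+t}$.

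If $\rho^*$ is obtained from $\rho$ by fixing $s$ more variables, then
\begin{equation}\label{eq:ratio}
  \Pr[\ \R_p=\rho\ ]=\Big(\frac{2p}{1-p}\Big)^s\,\Pr[\ \R_p=\rho^*\ ].
\end{equation}
When $p=1-e^{-\tau}$ and $0\le\tau\le1$, we have $p\ge\tau/2$ and $2p/(1-p)\le4\tau$. We use the Switching Lemma in the form stated in \cite[Theorem 4]{Ros}.

\begin{thm}[Switching Lemma \cite{Has}]\label{thm:SL}
There is a constant $C_0\ge1$ with the following property. If $f$ is computed by a decision list of width $w$, then $f\uhr\R_p$ has decision tree depth at least $d$ with probability at most $(C_0pw)^d$.
\end{thm}

\subsection{Fourier multipliers}

We write $f=\sum_A\widehat f(A)\chi_A$, where $\chi_A(x)=(-1)^{\sum_{v\in A}x_v}$. Let $\langle f,g\rangle=\Ex[fg]$ and $\|f\|^2=\langle f,f\rangle$. The \emph{Fourier $\ell_1$-norm} of $f$ is $\sum_A|\widehat f(A)|$.

\begin{thm}[Fourier growth \cite{Man}; see {\cite[\S4.4]{OD}}]\label{thm:Man}
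If $f$ is computed by a CNF formula of width $w\ge1$, then $\sum_{|A|\le k}|\widehat f(A)|\le O(w)^k$ for all $k\ge1$.
\end{thm}

For $V\subseteq[n]$ and $\varphi:\mathbb Z\to\mathbb R$, let $\varphi(L_V)$ be the linear operator that multiplies each $\chi_A$ by $\varphi(|A\cap V|)$. We abbreviate $L_{[n]}$ by $L$. These operators commute with each other. Moreover, $\varphi(L_V)$ commutes with every restriction that leaves $V$ free.

Suppose a random function $v$ and a random set $W$ are jointly distributed, and $\rho$ leaves $W$ free and gives the other variables independent uniform values. By convexity,
\begin{equation}\label{eq:convex}
  \|\Ex v\|^2\le\Ex\|v\|^2=\Ex\|v\uhr\rho\|^2.
\end{equation}

\section{Relative shrinkage of DNF formulas}

We need a non-monotone variant of a classical inequality for increasing events (compare \cite[Theorem 2.38]{Gri}).

\begin{la}\label{la:subcube}
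Let $\alpha\ge1$, $\theta=2^{-\alpha}$ and $p=1-2\theta$. Every Boolean function $f$ satisfies $\Pr[\ f\uhr\R_p\equiv1\ ]\le\Pr[f]^\alpha$.
\end{la}

\begin{proof}
We use induction on the number of variables, the case of no variables being trivial. Let $a\ge b$ be the acceptance probabilities of the two subfunctions obtained by fixing the first variable. If that variable is left free, then both subfunctions must become identically $1$. So the probability in question is at most
\[
  \theta a^\alpha+\theta b^\alpha+(1-2\theta)b^\alpha=\theta\big(a^\alpha+(2b)^\alpha-b^\alpha\big).
\]
Convexity and $a\ge b$ give $(2b)^\alpha-b^\alpha\le(a+b)^\alpha-a^\alpha$. The bound is therefore at most $((a+b)/2)^\alpha$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:shrink}]
Let $\theta=e^{-\tau}/2$, the probability that $\R^\tau$ satisfies a given literal. Let $\gamma=\tau/(\tau+\ln2)$, so that $\theta^{-\gamma}=e^\tau$ and $\theta=2^{-1/(1-\gamma)}$. Define
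\[
  \mu_j:=\Pr[\ T_j\text{ is the first term satisfied by }\R^\tau\ ]=\theta^{|T_j|}\,\sigma_{G_j}(\tau).
\]
Since $\mu_j\le\theta^{|T_j|}$, we have
\[
  2^{-|T_j|}\sigma_{G_j}(\tau)=\mu_j\,\big(\theta^{|T_j|}\big)^{-\gamma}\le\mu_j^{1-\gamma}.
\]
Summing over $j$, we conclude that
\begin{align*}
  \sum_j2^{-|T_j|}\sigma_{G_j}(\tau)
  &\le m^\gamma\Big(\sum_j\mu_j\Big)^{1-\gamma}&&\text{(Jensen's inequality)}\\
  &\le m^\gamma\,\Pr[\ F\uhr\R^\tau\equiv1\ ]^{1-\gamma}\\
  &\le m^\gamma\,\Pr[F]&&\text{(Lemma \ref{la:subcube} with $\alpha=1/(1-\gamma)$)}.\qedhere
\end{align*}
\end{proof}

\begin{quote}
For example, expand $\bigwedge_{i\le k}(x_i\vee y_i)$ into $m=2^k$ terms, in lexicographic order with $x_i$ before $y_i$. Then $G_j$ requires $x_i=0$ for every $y_i\in T_j$, and the left side of Theorem \ref{thm:shrink} equals $(1-e^{-\tau}/4)^k$. Most of the sum (\ref{eq:KL}) comes from indices with $\Pr[G_j]\approx m^{-1/3}$.

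By contrast, let $G$ be the AND of $k$ disjoint parities of $k$ bits each. It too has polynomially small probability, but $\sigma_G(\tau)=(1-e^{-\tau k}/2)^k$ is already constant at $\tau=(\ln k)/k$. Theorem \ref{thm:shrink} says that formulas like this one carry little weight in (\ref{eq:KL}).
\end{quote}

\section{Polynomial approximation of CNF formulas}

This section proves Theorem \ref{thm:approx}. We fix the integer $w\ge2$, and all terms have at most $w$ literals. The definition of $\Phi$ gives, for every CNF formula $H$ and integer $\ell\ge0$,
\begin{equation}\label{eq:Phi}
  \sigma_H(\ell/w)\le e^{2\ell}\,\Phi(H)\qquad\text{and}\qquad2^{-w}\le\Phi(H)\le2.
\end{equation}
We will split $1-G$ into pieces of the following kind.

\begin{df}
A \emph{guarded list} consists of a CNF formula $H$, the \emph{guard}, and a sequence of terms $S_1,S_2,\dots$. Let $V_i=\Vars(S_i)$ and
\[
  b_i:=H\cdot S_i\cdot\prod_{i'<i}(1-S_{i'}).
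\]
The functions $b_i$ are $0/1$-valued and have disjoint supports. For a restriction $\rho$, define
\begin{itemize}
\item $U(\rho):=\{i: b_i\uhr\rho\not\equiv0\}$, the set of \emph{useful indices},
\item $s_i(\rho):=|V_i\cap\Stars(\rho)|$,
\item $D(\rho):=$ the decision tree depth of the vector-valued function $(b_i\uhr\rho)_i$.
\end{itemize}
\end{df}

The function $(b_i)_i$ is computed by a decision list of width $w$: the forbidden terms of $H$ come first and output the zero vector, and the terms $S_i$ follow.

\subsection{Shrinkage and switching of guarded lists}

The next lemma is the encoding argument of \cite{LWZ,Ros}, with weights added and with the guard kept track of.

\begin{la}\label{la:useful}
For $0<\tau\le1$ and every function $\omega\ge0$,
\[
  \Ex_{\rho\sim\R^\tau}\Big[\ \sum_{i\in U(\rho)}\omega(s_i(\rho))\ \Big]\le\sigma_H(\tau)\sum_{s=0}^w\binom ws(4\tau)^s\,\omega(s).
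\]
\end{la}

\begin{proof}
Given $i\in U(\rho)$, let $\rho^*$ extend $\rho$ by fixing the free variables of $S_i$ so as to satisfy $S_i$. Some input $x$ consistent with $\rho$ has $b_i(x)=1$, and this $x$ is also consistent with $\rho^*$. Hence $\rho^*$ satisfies no forbidden term of $H$, and $S_i$ is the first term of the list that it satisfies. So $\rho^*$ determines $i$. Together with the subset $V_i\cap\Stars(\rho)$ of $V_i$, it also determines $\rho$. Now apply (\ref{eq:ratio}) and sum over $\rho^*$ and the subset.
\end{proof}

We also need a switching lemma whose failure probability scales with $\Phi(H)$.

\begin{la}\label{la:switch}
There are absolute constants $0<c\le1/2$ and $C_1$ such that, for all $p\le c/w$,
\[
  \Ex_{\rho\sim\R_p}\big[\ 32^{D(\rho)}\cdot\mathbf 1\{U(\rho)\ne\emptyset\}\ \big]\le C_1\,\Phi(H).
\]
\end{la}

\begin{proof}
Choose $c$ so that $44e^2C_0c=1/64$. It suffices to show, for every integer $d\ge0$, that
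\begin{equation}\label{eq:tail}
  \Pr[\ U(\rho)\ne\emptyset\text{ and }D(\rho)\ge d\ ]=O\big(64^{-d}\,\Phi(H)\big).
\end{equation}
For $d=0$, this probability is at most $\sigma_H(1/w)\le e^2\Phi(H)$. For $d>w$, Theorem \ref{thm:SL} bounds it by $128^{-d}\le64^{-d}2^{-w}$. So assume $1\le d\le w$.

Generate $\rho$ in two steps. First draw $\rho'\sim\R^{d/w}$, whose star probability is $p'\ge d/2w\ge p$. Then apply $\R_{p/p'}$ to its free variables. Call $\rho'$ \emph{live} if it satisfies no forbidden term of $H$. If $U(\rho)\neq\emptyset$, then $\rho'$ is live. Restrict the forbidden terms of $H$ by $\rho'$, discard those that become false, and call the inclusion-minimal ones among the rest \emph{minimal}. We distinguish three cases, which together cover every live $\rho'$.

\medskip\noindent\emph{Case 1: some $i\in U(\rho')$ has $s_i(\rho')\ge22d$.} Note that
\begin{equation}\label{eq:binom}
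  \sum_{s\ge22d}\binom ws\Big(\frac{4d}w\Big)^s\le\sum_{s\ge22d}\Big(\frac{4ed}s\Big)^s\le2^{1-22d}.
\end{equation}
By Lemma \ref{la:useful} and (\ref{eq:Phi}), this case has probability at most $2^{1-22d}e^{2d}\Phi(H)$.

\medskip\noindent\emph{Case 2: some minimal term $S$ has $s\ge22d$ literals.} Let $\rho^*$ extend $\rho'$ by satisfying $S$. Let $K(\rho^*)$ be the set of variables common to all forbidden terms of $H$ that $\rho^*$ satisfies; we define $K$ to be empty for a restriction that satisfies none. Each of these terms restricts under $\rho'$ to a subset of $S$, and hence to $S$ itself. Therefore $\Vars(S)\subseteq K(\rho^*)$. The pair $(\rho^*,\Vars(S))$ determines $\rho'$. Put $\kappa=|K(\R^{d/w})|$, so that $\kappa\le w$. By (\ref{eq:ratio}) and (\ref{eq:binom}), this case has probability at most
\[
  \sum_{s\ge22d}\Big(\frac{4d}w\Big)^s\Ex\binom\kappa s
  \le\Ex\Big[\frac\kappa w\Big]\sum_{s\ge22d}\binom ws\Big(\frac{4d}w\Big)^s
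  \le2^{1-22d}\Ex\Big[\frac\kappa w\Big].
\]
To bound the expectation, free a further $(1-e^{-1/w})$-random set of variables. This set meets $K$ with probability $1-e^{-\kappa/w}\ge\kappa/2w$, and then no forbidden term remains satisfied. Hence $\Ex[\kappa/w]\le2\sigma_H((d+1)/w)\le2e^{2d+2}\Phi(H)$.

\medskip\noindent\emph{Case 3: $\rho'$ is live and neither case above occurs.} Then $(b_i\uhr\rho')_i$ is computed by a decision list of width less than $22d$, consisting of the minimal terms followed by the terms $S_i\uhr\rho'$ with $i\in U(\rho')$. By Theorem \ref{thm:SL}, the conditional probability that $D(\rho)\ge d$ is at most $(22dC_0p/p')^d\le(44C_0c)^d$. Since $\rho'$ is live with probability at most $e^{2d}\Phi(H)$, this case contributes at most $64^{-d}\Phi(H)$.

\medskip\noindent Adding the three contributions proves (\ref{eq:tail}).
\end{proof}

\subsection{Truncation of guarded lists}

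We want to remove the high-degree part of each $b_i$ while keeping it divisible by $S_i$. For this reason we measure degree only outside $V_i$, using the operator $L_{\overline{V_i}}$. The difficulty is that the errors for different $i$ might reinforce one another. They are governed by the functions
\[
  u_r:=\sum_i\binom{L_{V_i}}r\,b_i\qquad(0\le r\le w).
\]
If $W$ is $p$-random, then $\Ex\binom{|A\cap V_i\cap W|}r=p^r\binom{|A\cap V_i|}r$ for every $A$. Consequently
\begin{equation}\label{eq:ur}
  u_r=p^{-r}\,\Ex_W\Big[\ \sum_i\binom{L_{V_i\cap W}}r\,b_i\ \Big].
\end{equation}

\begin{la}\label{la:ur}
Let $c$ and $C_1$ be as in Lemma \ref{la:switch}, and let $p_0=c/2w$. Then
\begin{enumerate}
\item[(a)] $\|u_r\|\le(2e^9w/r)^r\sqrt{\Phi(H)}$ for $1\le r\le w$,
\item[(b)] $\|(1+p_0)^Lu_r\|\le p_0^{-r}\sqrt{C_1\Phi(H)}$ for $0\le r\le w$.
\end{enumerate}
\end{la}

\begin{proof}
(a) Use (\ref{eq:ur}) with $p=1-e^{-r/w}\ge r/2w$, and let $\rho$ have free set $W$. The operator $\binom{L_{V_i\cap W}}r$ has norm at most $2^{s_i(\rho)}$, and $\sum_i\|b_i\uhr\rho\|^2\le1$. Therefore
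\begin{align*}
  \|u_r\|^2
  &\le p^{-2r}\Ex_\rho\Big[\ \Big(\sum_{i\in U(\rho)}2^{s_i(\rho)}\,\|b_i\uhr\rho\|\Big)^2\ \Big]
  &&\text{(by (\ref{eq:convex}))}\\
  &\le p^{-2r}\Ex_\rho\Big[\ \sum_{i\in U(\rho)}4^{s_i(\rho)}\ \Big]
  &&\text{(Cauchy--Schwarz)}\\
  &\le p^{-2r}\,\sigma_H(r/w)\,(1+16r/w)^w
  &&\text{(Lemma \ref{la:useful})}\\
  &\le(2w/r)^{2r}e^{18r}\,\Phi(H)
  &&\text{(by (\ref{eq:Phi}))}.
\end{align*}

(b) Let $W$ and $W'$ be independent $p_0$-random sets. Since $\Ex\,2^{L_{W'}}=(1+p_0)^L$, equation (\ref{eq:ur}) gives
\[
  (1+p_0)^Lu_r=p_0^{-r}\Ex[v]\qquad\text{where}\qquad v:=\sum_i2^{L_{W'}}\binom{L_{V_i\cap W}}r\,b_i.
\]
Let $\rho$ have free set $W\cup W'$, so that its star probability is at most $c/w$. Write $D=D(\rho)$. Every $b_i\uhr\rho$ has degree at most $D$, and at most $2^D$ of these functions are nonzero. On characters of degree at most $D$, each of the two operators in $v$ has eigenvalues at most $2^D$. Hence
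\[
  \|v\uhr\rho\|\le4^D\sum_i\|b_i\uhr\rho\|\le4^D\,2^{D/2}\cdot\mathbf 1\{U(\rho)\ne\emptyset\}.
\]
Squaring, and applying (\ref{eq:convex}) and Lemma \ref{la:switch}, proves the claim.
\end{proof}

\begin{la}\label{la:cutoff}
For $0<\delta\le1/2$, there are integers $6w\le k_0\le k=O(w\log(w/\delta))$ and a function $\psi:\mathbb Z\to[0,1]$ with $\psi(y)=0$ for $y\le k_0$ and $\psi(y)=1$ for $y>k$, such that every guarded list satisfies
\[
  \Big\|\sum_i\psi(L_{\overline{V_i}})\,b_i\Big\|\le\delta\sqrt{\Phi(H)}.
\]
\end{la}

\begin{proof}
Let $B$ be a sufficiently large integer constant, let $r_0=\lceil\log(2/\delta)\rceil$, and let $k_0=Bwr_0$. For $j\in[w]$, set $n_j=Bw$ if $j\le r_0$, and $n_j=\lceil Bw/j\rceil$ otherwise. Take independent $X_j$, each uniform on $\{0,\dots,n_j-1\}$, and define
\[
  \psi(y):=\Pr[\ y-X_1-\dots-X_w>k_0\ ],\qquad k:=k_0+\sum_{j\in[w]}(n_j-1).
\]
Then $k\le2Bwr_0+Bw(1+\ln w)$, as required.

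Let $\nabla\psi(y)=\psi(y)-\psi(y-1)$. Averaging over $X_j$ and then applying $\nabla$ maps a function $g(y)$ to $(g(y)-g(y-n_j))/n_j$. So $|\nabla^r\psi|\le\prod_{j\le r}(2/n_j)$ for $r\le w$. In particular,
\begin{equation}\label{eq:diff}
  |\nabla^r\psi|\le(2/Bw)^r\ \text{ if }r\le r_0,\qquad|\nabla^r\psi|\le(2r/Bw)^r\ \text{ if }r>r_0.
\end{equation}
Also $\nabla^r\psi(y)=0$ for all $y\le k_0$.

Newton's formula states that $\psi(y-z)=\sum_{r=0}^w(-1)^r\binom zr\nabla^r\psi(y)$ for integers $0\le z\le w$. We apply it to each character $\chi_A$, with $y=|A|$ and $z=|A\cap V_i|$. This gives
\[
  \sum_i\psi(L_{\overline{V_i}})\,b_i=\sum_{r=0}^w(-1)^r\,(\nabla^r\psi)(L)\,u_r.
\]
For $r\le r_0$, only the part of $u_r$ above degree $k_0$ contributes. By Lemma \ref{la:ur}(b) and (\ref{eq:diff}), the $r$th summand has norm at most
\[
  (2/Bw)^r\,p_0^{-r}(1+p_0)^{-k_0}\sqrt{C_1\Phi(H)}\le(4/Bc)^r\,e^{-Bcr_0/4}\sqrt{C_1\Phi(H)}.
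\]
For large $B$, these norms add up to at most $\frac\delta2\sqrt{\Phi(H)}$. For $r>r_0$, Lemma \ref{la:ur}(a) and (\ref{eq:diff}) bound the norm by $(4e^9/B)^r\sqrt{\Phi(H)}\le2^{-r}\sqrt{\Phi(H)}$. These norms also add up to at most $\frac\delta2\sqrt{\Phi(H)}$.
\end{proof}

\subsection{From guarded lists to CNF formulas}

Applying Lemma \ref{la:cutoff} directly to $G$, with an empty guard, would give only absolute error. Instead we erase the clauses of $G$ gradually and treat each stage separately. The later stages have a larger value of $\Phi$. They compensate by depending on fewer variables.

\begin{proof}[Proof of Theorem \ref{thm:approx}]
Give each variable $v$ an independent exponential random time $Y_v$ of mean $1$. Let $W_t=\{v:Y_v<t\}$, which is a $(1-e^{-t})$-random set. Let $G^t$ be the conjunction of those $\neg S_i$ with $V_i\cap W_t=\emptyset$. Then $G^0=G$ and $G^\infty=1$, and $G^s\le G^t$ whenever $s\le t$. In this proof, $\Ex$ refers to the times $Y_v$. We have $\Ex\,\sigma_{G^t}(\tau)=\sigma_G(t+\tau)$, and therefore
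\begin{equation}\label{eq:shift}
  \Ex\,\Phi(G^t)\le e^{2tw}\,\Phi(G)\quad\text{ whenever $tw$ is an integer.}
\end{equation}

Let $t_0=0$ and $t_a=2^{a-1}/w$ for $1\le a\le h$, where $h$ is the first index with $t_h\ge1$. Let $t_{h+1}=\infty$. For $0\le a\le h$, consider the guarded list whose guard is $G^{t_{a+1}}$ and whose terms are the $S_i$ with $V_i\cap W_{t_a}=\emptyset$. Denote its functions by $b^a_i$, and put $b^a_i=0$ for the omitted indices. None of these functions depends on a variable in $W_{t_a}$. Since $\sum_ib^a_i=G^{t_{a+1}}-G^{t_a}$, we have
\[
  1-G=\sum_{a=0}^h\sum_ib^a_i.
\]

Take $\psi,k_0,k$ from Lemma \ref{la:cutoff} with $\delta=\sqrt\eps/4$. Write $b^a_i=S_i\cdot g^a_i$, where $g^a_i$ is either zero or a CNF formula of width at most $w$ in the variables outside $V_i$. Define
\[
  q_i:=\sum_{a=0}^h\Ex\big[\,(1-\psi)(L)\,g^a_i\,\big],\qquad Q:=\sum_iS_iq_i.
\]
Each $q_i$ has degree at most $k$. By Theorem \ref{thm:Man}, its Fourier $\ell_1$-norm is at most $(h+1)\cdot O(w)^k=w^{O(k)}$. Because $S_i\cdot\psi(L)g^a_i=\psi(L_{\overline{V_i}})b^a_i$, the error is
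\[
  1-G-Q=\sum_{a=0}^h\Ex[E_a]\qquad\text{where}\qquad E_a:=\sum_i\psi(L_{\overline{V_i}})\,b^a_i.
\]

The coefficient $\widehat{E_a}(A)$ vanishes unless $|A|>k_0$ and $A\cap W_{t_a}=\emptyset$. For such a large $A$, the second event has probability at most $e^{-t_ak_0}\le e^{-6t_aw}$. Apply Cauchy--Schwarz to each coefficient, sum over $A$, and use Lemma \ref{la:cutoff}:
\[
  \|\Ex E_a\|^2\le e^{-6t_aw}\,\Ex\|E_a\|^2\le e^{-6t_aw}\,\delta^2\,\Ex\,\Phi(G^{t_{a+1}}).
\]
For $a=0$, this is at most $e^2\delta^2\Phi(G)$ by (\ref{eq:shift}). For $a\ge1$, we have $\Ex\,\Phi(G^{t_{a+1}})\le e^{4t_aw}\Phi(G)$. This follows from (\ref{eq:shift}) when $a<h$, and from (\ref{eq:Phi}) and $t_h\ge1$ when $a=h$. Hence
\[
  \|1-G-Q\|\le\Big(e+\sum_{a\ge1}e^{-2^{a-1}}\Big)\,\delta\sqrt{\Phi(G)}\le4\delta\sqrt{\Phi(G)}=\sqrt{\eps\,\Phi(G)}.
\]
Finally, $1-G-Q$ vanishes wherever $G=1$. So $\|1-Q\|^2=\Pr[G]+\|1-G-Q\|^2$, which completes the proof.
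\end{proof}

\section{Counting algorithms for DNF formulas and decision lists}

The polynomials of Theorem \ref{thm:approx} are defined through averages that we do not know how to compute. It is enough that they exist, since a greedy search does nearly as well.

\begin{la}\label{la:greedy}
There is a deterministic algorithm that takes a CNF formula $G=\neg S_1\wedge\dots\wedge\neg S_M$ of width $w$ and a number $\eta>0$, runs in time $\poly(n,M,2^w,1/\eta)$, and outputs $z\ge\Pr[G]$ with the following guarantee. For all functions $q_1,\dots,q_M$ whose Fourier $\ell_1$-norms sum to at most $N$,
\[
  z\le\Big\|1-\sum_iS_iq_i\Big\|^2+2\eta N.
\]
\end{la}

\begin{proof}
Call the functions $S_i\chi_A$ \emph{atoms}. The algorithm maintains a set of atoms, initially empty. Let $Q$ be the orthogonal projection of the constant function $1$ onto their span, and let $g=1-Q$. As long as some atom $\xi$ has $|\langle g,\xi\rangle|>\eta$, the algorithm adds $\xi$ to the set. When no such atom remains, it outputs $z=\|g\|^2$.

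Since $\|\xi\|\le1$, each round lowers $\|g\|^2$ by at least $\eta^2$. There are thus at most $\eta^{-2}$ rounds. An atom has at most $2^w$ nonzero Fourier coefficients, each of the form $\pm2^{-|S_i|}$. So $Q$ can be found exactly by solving a linear system with $O(w)$-bit entries. The number $\langle g,S_i\chi_A\rangle$ is the Fourier coefficient of $gS_i$ at $A$, and $gS_i$ has at most $4^w(1+\eta^{-2})$ nonzero coefficients. Listing them for every $i$ finds a suitable atom if one exists. This gives the stated running time.

Every atom vanishes where $G=1$. Hence $g=1$ on those inputs, and $z\ge\Pr[G]$. For the upper bound, let $Q^*=\sum_iS_iq_i$. At termination $|\langle g,Q^*\rangle|\le\eta N$. Since $g$ is orthogonal to $Q$,
\[
  \|g\|^2=\langle g,1\rangle=\langle g,1-Q^*\rangle+\langle g,Q^*\rangle\le\tfrac12\|g\|^2+\tfrac12\|1-Q^*\|^2+\eta N.\qedhere
\]
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
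Delete every term that contains an earlier term, since it is never the first true term. Afterwards, no $G_j$ has an empty forbidden term. Write $P=\Pr[F]$, and set
\[
  \eps'=\eps/8,\qquad w=\lceil\log(m^2/\eps')\rceil.
\]
Obtain $G_j'$ from $G_j$ by dropping the forbidden terms that have more than $w$ literals. The restriction $\R^\tau$ satisfies such a term with probability at most $2^{-w}$. Therefore
\begin{equation}\label{eq:drop}
  \sigma_{G_j}(\tau)\le\sigma_{G_j'}(\tau)\le\sigma_{G_j}(\tau)+m2^{-w}.
\end{equation}
Note that $m^{\tau/(\tau+\ln2)}\le e^{\tau\log m}\le e^{\tau w}$. Combining Theorem \ref{thm:shrink} with (\ref{eq:KL}) and (\ref{eq:drop}) gives
\[
  \sum_j2^{-|T_j|}\sigma_{G_j'}(\ell/w)\le(e^\ell+m^22^{-w})P\le2e^\ell P.
\]
It follows that
\begin{equation}\label{eq:sumPhi}
  \sum_j2^{-|T_j|}\,\Phi(G_j')\le m2^{-w}P+2P\sum_{\ell\ge0}e^{-\ell}\le5P.
\end{equation}

Apply Theorem \ref{thm:approx} to $G_j'$ with error $\eps'$. The Fourier $\ell_1$-norms of the resulting polynomials sum to at most
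\[
  N=m\cdot2^{O(w\log w\log(w/\eps))},
\]
where the hidden constant is absolute. Run the algorithm of Lemma \ref{la:greedy} on each $G_j'$ with $\eta=2^{-w}/2N$, and call its output $z_j$. We return
\[
  Z:=\sum_j2^{-|T_j|}z_j.
\]
By Lemma \ref{la:greedy}, Theorem \ref{thm:approx}, and (\ref{eq:drop}) with $\tau=0$,
\begin{equation}\label{eq:zj}
  \Pr[G_j]\le z_j\le\Pr[G_j]+m2^{-w}+\eps'\,\Phi(G_j')+2^{-w}.
\end{equation}
Multiply by $2^{-|T_j|}$ and sum over $j$. By (\ref{eq:KL}) and (\ref{eq:sumPhi}), we get $P\le Z\le(1+7\eps')P\le(1+\eps)P$. The running time is $\poly(n,m,2^w,N)$, which is the claimed bound since $w=O(\lambda)$.
\end{proof}

The algorithm estimates every summand of (\ref{eq:KL}) from above, so it yields more than their total.

\begin{cor}[Output distribution of a decision list]
Given a decision list with $m$ terms of arbitrary width, the distribution of its output, conditioned on some term being true, can be computed deterministically up to total variation distance $\eps$ within the time bound of Theorem \ref{thm:main}.
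\end{cor}

\begin{proof}
Let $F$ be the disjunction of the terms. By (\ref{eq:zj}), the probability $2^{-|T_j|}z_j/Z$ is at least $1/(1+\eps)$ times the conditional probability that $T_j$ is the first true term. These two distributions on $j$ are therefore within distance $\eps$, and the output is a function of $j$.
\end{proof}

\section{Open problems}

\begin{op}\label{op:poly}
For constant $\eps$, can $\Pr[F]$ be approximated deterministically within a factor $1+\eps$ in polynomial time?
\end{op}

Our exponent has two factors of $\log\log m$. One is the harmonic sum in Lemma \ref{la:cutoff}, and the other is the base $O(w)$ in Theorem \ref{thm:Man}. The same algorithm would solve Open Problem \ref{op:poly} if Theorem \ref{thm:approx} held with $\ell_1$-norm $2^{O(w)}$ for constant $\eps$. That statement would imply the constant-error case of Mansour's conjecture (see \cite[Chapter 4]{OD}), so a different algorithm may be the easier route.

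\begin{op}
Extend Theorem \ref{thm:main} to arbitrary product distributions, as the Karp--Luby algorithm allows. The obstacle in our proof is that a term of large probability may then have many literals.
\end{op}

\begin{op}
Improve on the running time $m^{\widetilde O(\log m)}$ when $\eps=1/m$. In this range, the additive and multiplicative problems are equivalent by (\ref{eq:KL}), up to polynomial changes in $\eps$.
\end{op}

\end{document}
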